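\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{SC}{Section Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Ab}{Ab}
\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
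\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}

\title{Mordell Meets Grothendieck:\\ Separating the Rational Points of a Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Faltings' Theorem, a curve of genus at least two over a number field has finitely many rational points, but no algorithm is known to list them. We prove unconditionally that these points can be separated without being found: from the equations of the curve one can compute a finite set of primes, modulo one of which all its rational points are distinct. We deduce that listing the rational points of smooth projective curves is Turing equivalent to deciding whether such curves have a rational point. Hence Grothendieck's Section Conjecture alone makes Faltings' Theorem effective, and so does the conjecture that the Brauer--Manin obstruction is the only one for curves. The first implication removes the Bloch--Kato Conjecture from a result of Kim, and the second answers a question of Poonen. The main tool is an isogeny bound, for certain abelian varieties of unitary type, that does not involve heights.
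\end{abstract}

\section{Introduction}

\subsection{The Mordell Problem}

Throughout, a \emph{curve} is smooth, projective, and geometrically connected. Faltings~\cite{Fal} proved Mordell's conjecture on the rational points of curves.

\begin{theorem}[Faltings]\label{thm:mordell}
If $X$ is a curve of genus at least $2$ over a number field $K$, then $X(K)$ is finite.
\end{theorem}

The \emph{Mordell Problem} asks to compute $X(K)$, given $K$ and $X$. Solving it amounts to giving a computable bound on the heights of the rational points, and it is commonly called ``effective Mordell''. One can compute an upper bound for the \emph{number} of points~\cite{Szp}, but such a bound does not tell us when a list is complete. Methods such as Chabauty's determine $X(K)$ in many examples (see~\cite{Sto11}). The general problem is open, even over $\Q$.

\subsection{The Section Conjecture and the Existence Problem}

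The \emph{Existence Problem} asks, for the same input, only whether $X(K)$ is non-empty. It too is open, but it has a well-known conjectural solution. Write $G_K$ for the absolute Galois group of $K$. Each point of $X(K)$ gives a conjugacy class of sections of the surjection $\pi_1(X)\to G_K$, and Grothendieck predicted that there are no others.

\begin{SC}
Let $X$ be a curve of genus at least $2$ over a number field $K$. Every continuous section of $\pi_1(X)\to G_K$ comes from a point of $X(K)$.
\end{SC}

Under this conjecture, the emptiness of $X(K)$ is always witnessed by a finite \'etale cover none of whose twists is everywhere locally soluble. The same is true if the Brauer--Manin obstruction is the only obstruction to the Hasse principle for curves, as conjectured in~\cite{Poo06,Sto07}. In either case one decides the Existence Problem by looking for a point and for a witness at the same time. Once a point has been found, however, this procedure gives no way to show that no further points remain.

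\subsection{Main Results}

Our first result is unconditional. We write $J$ for the Jacobian of $X$ and $\F_v$ for the residue field of a prime $v$.

\begin{theorem}\label{thm:sep}
Given a number field $K$ and a curve $X/K$ of genus at least $2$, one can compute a finite set $T$ of primes of good reduction such that $X(K)\to X(\F_v)$ is injective for at least one $v\in T$. In particular, one can compute $N\geq1$ such that $P-Q\notin NJ(K)$ for all distinct $P,Q\in X(K)$.
\end{theorem}

The existence of $T$ is clear from Theorem~\ref{thm:mordell}. To compute it, one must exclude two unknown points, of unbounded height, that are congruent modulo every small prime.

\begin{theorem}\label{thm:reduce}
The Mordell Problem is Turing equivalent to the Existence Problem. To compute $X(K)$, it suffices to query $X$ and finitely many geometrically abelian \'etale covers of $X$, all defined over $K$.
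\end{theorem}

\begin{theorem}\label{thm:conditional}
There is an algorithm which, given $K$ and a curve $X/K$ of genus at least $2$, returns $X(K)$ whenever it halts. It halts under either of the following hypotheses:
\begin{enumerate}
\item[(i)] the Section Conjecture holds for the given curve $X/K$;
\item[(ii)] every curve of genus at least $2$ over $K$ without rational points has empty Brauer--Manin set.
\end{enumerate}
\end{theorem}

The strategy comes from the work of Bilu, Luca, Nieuwveld, Ouaknine, Purser, and Worrell~\cite{BLN} on zeros of linear recurrences. They isolate a zero in an arithmetic progression, pass the remaining progressions to an existence oracle, and implement the oracle by a local-global principle. A $p$-adic transcendence conjecture ensures that their search for the isolating modulus ends. In our setting the progressions become the cosets of $NJ(K)$, and the corresponding search ends by a $p$-adic transcendence \emph{theorem} of Waldschmidt.

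To isolate points we attach abelian varieties to them. Points that are congruent modulo enough primes give isogenous abelian varieties. For a suitable family, and outside a computable finite set of points, we bound the degree of the isogeny independently of the points. The offending pairs then lie on a computable one-dimensional subvariety of $X\times X$. A second application of the same argument, at the places where this subvariety meets the diagonal, confines them to a computable finite set.

We do not solve the Mordell Problem unconditionally, and we give no bound on running times.

\subsection{Related Work}

The closest result is due to Kim~\cite{Kim12}. For a curve over $\Q$ with a known rational point, he computes an integer $N$ as in Theorem~\ref{thm:sep}, assuming the Bloch--Kato Conjecture and two computability hypotheses on Selmer varieties and unipotent fundamental groups. He then uses the Section Conjecture to find $X(\Q)$. The passage from separation to enumeration by descent is thus his. We remove the three extra assumptions and allow every number field. Poonen~\cite[\S5]{Poo06} asked whether his conjecture on the Mordell--Weil sieve, together with finiteness of Tate--Shafarevich groups, yields an algorithm to list $X(K)$. He showed that these assumptions imply~(ii), so Theorem~\ref{thm:conditional} gives a positive answer.

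Earlier reductions of the Mordell Problem use oracles for larger classes of varieties. Kim~\cite{Kim03} uses arbitrary affine plane curves, from which a known point can be removed by sending it to infinity. Poonen~\cite{Poo09} uses smooth projective threefolds. Theorem~\ref{thm:reduce} lowers the dimension from three to one.

Alp\"oge and Lawrence~\cite{AL} solve the Mordell Problem assuming the Hodge, Tate, and Fontaine--Mazur Conjectures. Like them, and like~\cite{Fal,LV20}, we use a Kodaira--Parshin family and Faltings' lemma on traces. The isogeny estimate of Masser and W\"ustholz~\cite{MW} depends on the height of the abelian variety, so it applies only after a point has been found. Raynaud's estimate~\cite{Ray85} controls the variation of the height under isogeny, but not the degree. Our bound adapts the method of isogeny characters, as developed in~\cite{Ser72,Maz,LV14}. The family we use is of Atiyah--Kodaira type (see~\cite{ST}), and its monodromy is supplied by Landesman, Litt, and Sawin~\cite{LLS}. The use of coprime multiplicities goes back to Serre~\cite{Ser67} and Ribet~\cite{Rib83}.

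\section{Technical Background}\label{sec:background}

\subsection{Computation with Number Fields and Varieties}

We regard $\Qb$ as a subfield of $\C$ and put $\omega=e^{2\pi i/3}$, $E=\Q(\omega)$, and $\OO=\Z[\omega]$. The ring $\OO$ is a principal ideal domain. The letter $L$ always denotes a number field that is Galois over $\Q$ and contains $E$; in particular $L$ is totally complex. We write $h$ for its class number, and for each prime $v$ of $L$ we fix a generator $\pi_v$ of $v^h$. For $m=\sum_\tau m_\tau\tau\in\Z[\Gal(L/\Q)]$ and an element or ideal $x$ of $L$, we put $x^m=\prod_\tau\tau(x)^{m_\tau}$. Once an embedding $\Qb\subset\Qb_\ell$ is fixed, $x\mapsto x^m$ extends to a character of $(L\otimes\Q_\ell)^\times$.

We use the following standard algorithms without further comment. By the Hermite--Minkowski Theorem, one can list the extensions of a number field that have bounded degree and are unramified outside a given finite set. By quantifier elimination, a first-order formula over $\Qb$ defines a computable constructible set, whose closure and dimension are also computable. Finally, given varieties and morphisms over a number field, one can compute a finite set of primes outside which they spread out, with smoothness, \'etaleness, group laws, and intersections preserved.

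\subsection{$\ell$-adic Representations}

We write $\Frob_v$ for an arithmetic Frobenius element, and normalise the Artin map $\Art$ to send uniformisers to such elements. In this subsection $S$ is a finite set of primes of $L$ containing those above $\ell$.

A \emph{virtual character of size at most $d$} is a function $\tr\rho_1-\tr\rho_2$, where $\rho_1,\rho_2$ are continuous $\Q_\ell$-representations of $G_L$ of dimension at most $d$, unramified outside $S$. The coefficients of the characteristic polynomial of a representation are, up to sign, traces of its exterior powers. Hence any given integer polynomial in such coefficients is a virtual character of computably bounded size. The next lemma is from the proof of~\cite[Satz~5]{Fal}.

\begin{lemma}[Faltings]\label{lem:test}
Given $L,\ell,S,d$, one can compute a finite set $T$ of primes outside $S$, each lying over a rational prime that splits completely in $L$, such that every non-zero virtual character of size at most $d$ is non-zero at $\Frob_v$ for some $v\in T$.
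\end{lemma}

\begin{proof}
Let $L'$ be the compositum of the extensions of $L$ of degree at most $\ell^{2d^2}$ that are unramified outside $S$. The primes allowed in the statement have density one, so by Chebotarev's Theorem a search finds a set $T$ of them whose Frobenius classes cover $\Gal(L'/L)$. The $\Z_\ell$-span $R$ of the image of $\rho_1\oplus\rho_2$ is free of rank at most $2d^2$. Thus $G_L\to(R/\ell R)^\times$ factors through $\Gal(L'/L)$. By Nakayama's Lemma the conjugates of the $\Frob_v$, $v\in T$, span $R$, and $\tr\rho_1-\tr\rho_2$ is a linear form on $R$.
\end{proof}

The transcendence result we need is the following. It is due to Waldschmidt~\cite{Wal}; for this formulation see Henniart~\cite{Hen} or~\cite[\S2.4]{BH}.

\begin{theorem}[Waldschmidt]\label{thm:wald}
Let $\delta:G_L\to\Qb_\ell^\times$ be a continuous character, unramified outside $S$, such that $\delta(\Frob_u)$ is algebraic for every $u\notin S$. Then there are $j\geq1$ and $m\in\Z[\Gal(L/\Q)]$ such that $\delta(\Art x)^j=x^{-m}$ for all $x\in(L\otimes\Q_\ell)^\times$ close to $1$.
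\end{theorem}

In this situation, \emph{for each $v\notin S$ some positive power of $\delta(\Frob_v)$ lies in $L$}. Indeed, choose $k\geq1$ such that $\pi_v^k$ is sufficiently close to $1$ at all primes of $S$. Artin reciprocity for $\pi_v^k$ gives $\delta(\Frob_v)^{jkh}=\pi_v^{km}$.

\subsection{Abelian Varieties}

Homomorphisms of abelian varieties are taken over $\Qb$. By \emph{Faltings' Isogeny Theorem}~\cite{Fal} we mean the following two facts, valid over every number field $F$ of definition: $V_\ell A$ is a semisimple $G_F$-module, and $\Hom_{G_F}(V_\ell A,V_\ell A')$ is obtained from the group of $F$-homomorphisms $A\to A'$ by tensoring with $\Q_\ell$.

An abelian variety with an action of $\OO$ has \emph{signature} $(a,b)$ if $\omega$ acts on its Lie algebra with eigenvalues $\omega,\overline\omega$ of multiplicities $a,b$. \emph{We consider only signatures with $a,b\geq1$ and $\gcd(a,b)=1$}, and we put $n=a+b$. For a fixed signature and any finite set $S$ of primes of $L$, let $\Ab(L,S)$ be the class of abelian varieties $A$ with $\OO$-action of that signature, defined over $L$, which have good reduction outside $S$ and satisfy $A[15]\subset A(L)$. The last condition has two consequences. Inertia groups at primes not above $\ell$ act unipotently on $T_\ell A$~\cite[IX, 4.7]{SGA}, and all homomorphisms between members of $\Ab(L,S)$ are defined over $L$~\cite{Sil}.

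Let $A\in\Ab(L,S)$. For a prime $\lambda$ of $\OO$, the Tate module $T_\lambda A$ is free of rank $n$ over $\OO_\lambda$. Let $\cW_v$ be the finite, computable set of monic polynomials of degree $n$ over $\OO$ all of whose roots have absolute value $\sqrt{\Nm v}$. For $v\notin S$ there is a polynomial $P_{A,v}\in\cW_v$ which is the characteristic polynomial of $\Frob_v$ on $T_\lambda A$ for every $\lambda$ of residue characteristic different from that of $v$~\cite[Ch.~II]{Rib76}.

\begin{theorem}[Serre, Pink]\label{thm:SP}
Let $A\in\Ab(L,S)$, let $\lambda$ be a prime with $E_\lambda=\Q_\ell$, and let $G^\circ$ be the identity component of the Zariski closure of the image of $G_L$ in $\GL(V_\lambda A)$.
\begin{enumerate}
\item[(a)] If $\End_\OO(A)=\OO$, then $G^\circ$ contains $\SL(V_\lambda A)$.
\item[(b)] In all cases, the weights of each irreducible $G^\circ$-submodule of $V_\lambda A\otimes\Qb_\ell$ form a single orbit of the Weyl group.
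\end{enumerate}
\end{theorem}

Part (b) says that the highest weights are minuscule, which is~\cite[Corollary~5.11]{Pink}. In (a), the group $G^\circ$ is reductive and absolutely irreducible by Faltings' Isogeny Theorem. By Sen~\cite{Sen} it contains, after extension of scalars, a Hodge--Tate cocharacter. This has weights $0$ and $1$, with multiplicities $a$ and $b$ in some order. Serre~\cite[Proposition~5]{Ser67} proved that a connected reductive group acting irreducibly and containing such a cocharacter, with coprime positive multiplicities, is the full linear group.

We also need a standard consequence of Raynaud's work on finite flat group schemes (compare~\cite{LV14}). The deduction is given in Appendix~\ref{sec:raynaud}.

\begin{lemma}\label{lem:raynaud}
Let $\ell$ be an odd prime unramified in $L$, and let $\mathfrak l$ be a prime of $\Qb$ above $\ell$, with residue field $\Fb_\ell$. Let $A/L$ be an abelian variety with good reduction above $\ell$, and let $\delta$ be the determinant of a $G_L$-stable subspace of $A[\ell]\otimes\Fb_\ell$ of dimension $r$. Then there is $m\in\Z[\Gal(L/\Q)]$, with $0\leq m_\tau\leq r$, such that $\delta(\Art x)\equiv x^{-m}\bmod\mathfrak l$ for all $x\in(\OO_L\otimes\Z_\ell)^\times$.
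\end{lemma}

\section{Representation of Points by Abelian Varieties}\label{sec:family}

Let $X/K$ be a curve of genus at least $2$.

\begin{definition}
A \emph{family over $X$} consists of the following data over $\Qb$:
\begin{itemize}
\item a connected finite \'etale cover $f:Y\to X_{\Qb}$;
\item an abelian scheme $\cA\to Y$ with an $\OO$-action of some signature $(a,b)$ as above, together with a trivialisation of $\cA[15]$;
\item a closed embedding $\cA\subset\PP^\nu\times Y$ over $Y$, under which $\omega$ acts by a linear automorphism of $\PP^\nu$.
\end{itemize}
The family is \emph{irreducible} if every subgroup of finite index in $\pi_1(Y(\C),y)$ acts irreducibly on the $\omega$-eigenspace of $H_1(\cA_y,\C)$.
\end{definition}

A family is described by finitely many polynomials, subject to conditions that can be checked by elimination. So the families over $X$ can be enumerated. We shall never need to test irreducibility.

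\begin{proposition}\label{prop:family}
There exists an irreducible family over $X$.
\end{proposition}

\begin{proof}
Choose a connected \'etale cover $X_0\to X_{\Qb}$ of genus $\gamma\geq10$. Let $H$ be the Heisenberg group of order $27$ and exponent $3$, with generators $g_1,g_2$ and central commutator $c=[g_1,g_2]$. Its irreducible representations are nine characters, trivial on $c$, and two representations $\varrho,\overline\varrho$ of dimension $3$, on which $c$ acts as $\omega,\overline\omega$. For $x\in X_0(\C)$, define a surjection $\varphi$ from $F=\pi_1(X_0(\C)\setminus\{x\})$ to $H$ by sending the first pair of standard generators to $g_1,g_2$ and the others to $1$. A loop around $x$ maps to $c^{\pm1}$.

We first recall Kodaira's construction, which lets $x$ move. The fundamental group $\Pi$ of the complement of the diagonal in $X_0(\C)^2$ is an extension of $\pi_1(X_0(\C))$ by $F$. Let $\Pi_1\supset F$ be the subgroup of finite index that fixes the $H$-conjugacy class of $\varphi$. The centraliser of $H$ in $\Pi_1/\ker\varphi$ is a central extension of the surface group $\Pi_1/F$ by $\Z/3$. It splits over any subgroup of index $3$, since restriction multiplies its class in $H^2(\,\cdot\,,\Z/3)\cong\Z/3$ by $3$. Thus $\varphi$ extends to the preimage in $\Pi_1$ of such a subgroup. By Riemann's Existence Theorem we obtain, over $\Qb$, a connected \'etale cover $Y\to X_0$ and a smooth family of curves $\cC\to Y$ with $H$-action. The fibre $\cC_y$ is an $H$-cover of $X_0$ branched exactly at the image of $y$.

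Let $\cA$ be the image of $(1+g_1+g_1^2)(1-c)$ on the relative Jacobian of $\cC/Y$, and let $\omega$ act on it as $c$. The element $g_1$ fixes exactly one line in each of $\varrho$ and $\overline\varrho$. Hence the $\omega$-eigenspace of $H_1(\cA_y,\C)$ is $M=\Hom_H(\varrho,H_1(\cC_y,\C))$. By the Chevalley--Weil formula, the multiplicities of $\varrho$ and $\overline\varrho$ in $H^0(\cC_y,\Omega^1)$ are, in some order,
\[
3(\gamma-1)+3\cdot\tfrac13=3\gamma-2\qquad\text{and}\qquad 3(\gamma-1)+3\cdot\tfrac23=3\gamma-1 .
\]
These two coprime numbers form the signature of $\cA$.

We now use~\cite[Theorem~1.3]{LLS}, which states the following for covers with one branch point. Let $\Mod_\varphi$ be the stabiliser of $\varphi$ in the pure mapping class group $\Mod_{\gamma,2}$, the marked points being $x$ and the base point. Suppose that $\gamma>\max(2r+1,r^2)$, where $r$ is the largest dimension of an irreducible representation of $H$. Then the identity component of the Zariski closure of the image of $\Mod_\varphi$ is the commutator subgroup of the centraliser of $H$ in $\Sp(H_1(\cC_y,\C))$.

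Here $r=3$, so the theorem applies. Since $\varrho$ is not self-dual, the resulting group acts on $M$ as $\SL(M)$. By the Birman sequence, $\Pi$ is the kernel of $\Mod_{\gamma,2}\to\Mod_\gamma$. The monodromy group of $\cC/Y$ is commensurable with the image of the normal subgroup $\Pi\cap\Mod_\varphi$. Therefore its image in $\GL(M)$ either is finite or has Zariski closure containing $\SL(M)$.

Suppose it is finite. The curves $\cC_y/\langle c\rangle$ are \'etale covers of the fixed curve $X_0$, so the monodromy on all of $H_1(\cC_y,\C)$ is then finite. As $Y$ is compact, the period map is constant, and by Torelli's Theorem all the $\cC_y$ are isomorphic. A single curve would then have infinitely many non-constant maps to $X_0$, contrary to de Franchis' Theorem. So the Zariski closure contains $\SL(M)$, which gives irreducibility.

Finally, replace $Y$ by a connected \'etale cover that trivialises $\cA[15]$. Starting from any projective embedding of $\cA$ over $Y$, compose $z\mapsto(z,\omega z,\omega^2z)$ with the Segre map to make $\omega$ linear.
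\end{proof}

Fix a family. Let $\Theta_y$ be the hyperplane class on $\cA_y$. It is $\omega$-invariant, and $\mu=\Theta_y^n$ does not depend on $y$. A homomorphism $\phi:\cA_y\to\cA_{y'}$ has \emph{complexity at most $d$} if its graph, in the Segre embedding $\PP^\nu\times\PP^\nu\subset\PP^{\nu'}$, is the zero set of a collection of forms of degree $d$. The graph has degree $(\Theta_y+\phi^*\Theta_{y'})^n$, and a variety of degree at most $d$ is cut out set-theoretically by forms of degree $d$. Hence, for a positive integer $\kappa$,
\begin{equation}\label{eq:complexity}
\kappa\Theta_y-\phi^*\Theta_{y'}\text{ is nef}\quad\Longrightarrow\quad\phi\text{ has complexity at most }(1+\kappa)^n\mu .
\end{equation}
Define
\begin{align*}
\Xi_d&=\{y\in Y(\Qb):\text{some element of }\End_\OO(\cA_y)\setminus\OO\text{ has complexity at most }d\},\\
Z_d&=\{(y,y')\in Y(\Qb)^2:\text{some element of }\Hom_\OO(\cA_y,\cA_{y'})\setminus\{0\}\text{ has complexity at most }d\}.
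\end{align*}

\begin{lemma}\label{lem:loci}
The sets $\Xi_d$ and $Z_d$ are constructible and computable. If the family is irreducible, then
\begin{equation}\label{eq:finite}
\Xi_d\text{ is finite, and }\{y:(y,y')\in Z_d\}\text{ is finite for every }y'\in Y(\Qb).
\end{equation}
\end{lemma}

\begin{proof}
In characteristic zero, a closed subgroup of $\cA_y\times\cA_{y'}$ that projects bijectively to $\cA_y$ is the graph of a homomorphism. So the existence of an $\OO$-linear homomorphism of complexity at most $d$ is a first-order condition, obtained by quantifying over the coefficients of boundedly many forms. By B\'ezout's inequality its graph has degree at most $d^{\nu'}$, whereas the graph of $x\in\OO$ has degree $(1+|x|^2)^n\mu$. To express ``not in $\OO$'' it therefore suffices to exclude an explicit finite list. This proves the first assertion.

If $\Xi_d$ is infinite then it is cofinite, so its defining formula holds at the geometric generic point of $Y_\C$. The resulting endomorphism is defined over a finite extension of $\C(Y)$, so it commutes with a subgroup of finite index in $\pi_1(Y(\C))$. By irreducibility it is a scalar on the $\omega$-eigenspace $H_1(\cA_y,\Q)\otimes_E\C$. It then lies in $E$, hence in $\OO$, a contradiction.

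In the same way, an infinite fibre of $Z_d$ gives a non-zero $\OO$-linear homomorphism from the geometric generic fibre to the constant variety $\cA_{y'}$. This yields a non-zero linear form on the $\omega$-eigenspace that is invariant under a subgroup of finite index. That is impossible, as the eigenspace is irreducible of dimension $n\geq2$.
\end{proof}

\section{Bounding Isogenies without Heights}\label{sec:isogeny}

Fix $L$, a finite set $S$ of primes of $L$, and a signature $(a,b)$. In this section ``computable'' means computable from these data alone. Enlarging $S$ enlarges $\Ab(L,S)$, so every set of primes constructed below can be made to avoid any given finite set.

Let $P\in\cW_v$ have roots $\alpha_1,\dots,\alpha_n$. Its \emph{partial products} are the numbers $\alpha_I=\prod_{i\in I}\alpha_i$ with $\emptyset\neq I\subsetneq\{1,\dots,n\}$. We call $P$ \emph{generic} if no partial product has a positive power in $L$. Let $e\geq1$ be divisible by the order of every root of unity of degree at most $n!\,[L:\Q]$. If some positive power of $\alpha_I$ lies in $L$, then the conjugates of $\alpha_I$ over $L$ differ from it by roots of unity in the splitting field of $P$ over $L$, and so $\alpha_I^e\in L$. In particular, genericity is decidable.

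\begin{lemma}\label{lem:generic}
One can compute a finite set $T$ of primes outside $S$ such that, for every $A\in\Ab(L,S)$ with $\End_\OO(A)=\OO$, the polynomial $P_{A,v}$ is generic for some $v\in T$.
\end{lemma}

\begin{proof}
Choose a prime $\ell$ that splits completely in $L$, and add the primes above it to $S$. Fix $\Qb\subset\Qb_\ell$, let $\lambda$ be the induced prime of $\OO$, and let $\rho$ be the representation of $G_L$ on $V_\lambda A\cong\Q_\ell^n$.

Let $\cM$ be the finite set of $m\in\Z[\Gal(L/\Q)]$ with $0\leq m_\tau\leq ne$ for which there is an integer $w$ such that $(1+\iota)m=w\sum_\tau\tau$ for every complex conjugation $\iota\in\Gal(L/\Q)$. For such $m$ and $x\in L^\times$, every conjugate of $x^m$ has absolute value $\Nm(x)^{w/2}$. By Kronecker's Theorem, $\varepsilon^{em}=1$ for every unit $\varepsilon$ of $L$.

For a finite id\`ele $x$, write $x^h=\pi u$ with $\pi\in L^\times$ and $u$ a unit at every prime, and put $\psi_m(x)=u_\ell^{-em}\in\Z_\ell^\times$. By the preceding paragraph this is a well-defined continuous character. It is trivial on $L^\times$ and on the local units away from $\ell$. Class field theory makes it a character of $G_L$, unramified outside $\ell$, with $\psi_m(\Frob_v)=\pi_v^{em}$. The function
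\[
\Phi(\sigma)=\prod_{r=1}^{n-1}\ \prod_{m\in\cM}\det\bigl(\psi_m(\sigma)-\Lambda^r\rho(\sigma)^{e^2h}\bigr)
\]
is a virtual character whose size is bounded computably and independently of $A$. Let $T$ be the set given by Lemma~\ref{lem:test} for this bound.

On the commutator subgroup of $G_L$ all the $\psi_m$ are trivial, and the image of this subgroup under $\rho$ is Zariski dense in $\SL_n$ by Theorem~\ref{thm:SP}(a). For $0<r<n$, the function $g\mapsto\det(1-\Lambda^rg^{e^2h})$ is non-zero at a general diagonal matrix of $\SL_n$. Hence $\Phi\neq0$, and so $\Phi(\Frob_v)\neq0$ for some $v\in T$.

Let $p$ be the rational prime below $v$, and suppose that $P_{A,v}$ is not generic. Then $\beta=\alpha_I^e\in L$ for some partial product, say with $|I|=r$. We have $\beta\,\iota(\beta)=p^{re}$ for every complex conjugation $\iota$. The group $\Gal(L/\Q)$ permutes the primes above $p$ simply transitively. Hence $(\beta)=v^m$ for a unique $m$, and this $m$ lies in $\cM$, with $w=re$. The unit $\beta^h/\pi_v^m$ has all its conjugates of absolute value $1$, so its $e$-th power is $1$. Thus $\alpha_I^{e^2h}=\psi_m(\Frob_v)$, which forces $\Phi(\Frob_v)=0$, a contradiction.
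\end{proof}

\begin{proposition}\label{prop:isogeny}
One can compute a positive integer $B_1$ with the following property. If $A,A'\in\Ab(L,S)$ satisfy $\End_\OO(A)=\OO$ and $\Hom_\OO(A,A')\neq0$, then there is an $\OO$-linear isogeny $A\to A'$ of degree at most $B_1$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:generic} twice, to obtain sets $T_1,T_2$ with no residue characteristic in common. We shall compute integers $k(\lambda)\geq1$, equal to $1$ outside a computable finite set of primes $\lambda$ of $\OO$, such that for every $A$ as in the statement
\begin{equation}\label{eq:nosub}
A[\lambda^{k(\lambda)}]\text{ has no $G_L$-stable free $\OO/\lambda^{k(\lambda)}$-submodule of rank $r$ with $0<r<n$.}
\end{equation}

\emph{Large primes.} Consider the algebraic integers $\alpha_I^h-\pi_v^m$, where $v\in T_1$, the number $\alpha_I$ is a partial product of a generic member of $\cW_v$, and $0\leq m_\tau\leq n$. There are finitely many, and they are non-zero by genericity. Call an odd prime $\ell$ \emph{large} if it divides none of their norms, is unramified in $L$, and lies below no prime of $S\cup T_1$. We claim that $k(\lambda)=1$ satisfies~\eqref{eq:nosub} when $\lambda$ divides a large $\ell$.

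Suppose that $W\subset A[\lambda]$ is a stable $\OO/\lambda$-subspace of dimension $r$, with $0<r<n$, and let $\delta$ be its determinant. Fix a prime $\mathfrak l$ of $\Qb$ above $\lambda$. Inertia away from $\ell$ acts unipotently, so $\delta$ is unramified outside $\ell$. Apply Lemma~\ref{lem:raynaud} to $W\otimes_{\OO/\lambda}\Fb_\ell$, and let $m$ be the resulting exponent. Choose $v\in T_1$ with $P_{A,v}$ generic. Artin reciprocity for $\pi_v$ gives $\delta(\Frob_v)^h\equiv\pi_v^m\bmod\mathfrak l$. But $\delta(\Frob_v)$ is the reduction of a partial product $\alpha_I$ of $P_{A,v}$. So $\mathfrak l$ divides $\alpha_I^h-\pi_v^m$, a contradiction.

\emph{The remaining primes.} Let $\lambda$ divide a prime $\ell$ that is not large. Choose $i\in\{1,2\}$ such that $T_i$ contains no prime above $\ell$, and let $S_\ell$ consist of $S$ and the primes above $\ell$. For $u\notin S_\ell$ put
\[
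R_u(t)=\prod_{P\in\cW_u}\ \prod_I\,(t-\alpha_I)\in\OO[t],
\]
the inner product being over the partial products of $P$. For $v\in T_i$, let $R_v^*$ be the same product taken over the generic $P$ only. For $k\geq1$, let $\cD_k$ be the set of pairs $(\delta,v)$, where $v\in T_i$ and $\delta:G_L\to(\OO/\lambda^k)^\times$ is a continuous character unramified outside $S_\ell$, such that
\[
R_v^*(\delta(\Frob_v))=0\qquad\text{and}\qquad R_u(\delta(\Frob_u))=0\ \text{ for all }u\notin S_\ell\text{ with }\Nm u\leq k .
\]
Each $\cD_k$ is finite and computable, and reduction maps $\cD_{k+1}$ to $\cD_k$.

Suppose that no $\cD_k$ is empty. The inverse limit then contains a pair $(\delta,v)$ with $\delta:G_L\to\OO_\lambda^\times$. Fix an embedding $\Qb\subset\Qb_\ell$ inducing $\lambda$. All the values $\delta(\Frob_u)$, $u\notin S_\ell$, are algebraic, and $\delta(\Frob_v)$ is a partial product of a generic polynomial. By Theorem~\ref{thm:wald} and the observation following it, a positive power of $\delta(\Frob_v)$ lies in $L$. This contradicts genericity.

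Hence we can compute $\cD_1,\cD_2,\dots$ until we reach an empty set $\cD_k$, and we put $k(\lambda)=k$. To check~\eqref{eq:nosub}, suppose that $W\subset A[\lambda^k]$ is stable and free of rank $r$, with $0<r<n$. The ring $\OO/\lambda^k$ is self-injective, so $W$ is a direct summand. Thus $\Lambda^rW$ is a stable direct summand of rank one in $\Lambda^rA[\lambda^k]$; let $\delta$ be its character. For $u\notin S_\ell$, the value $\delta(\Frob_u)$ is a root of the characteristic polynomial $\prod_{|I|=r}(t-\alpha_I)$ formed from $P_{A,u}$. If $v\in T_i$ is such that $P_{A,v}$ is generic, then $(\delta,v)\in\cD_k$, a contradiction.

\emph{The degree.} Since $\End_\OO(A)=\OO$, Poincar\'e reducibility shows that $A$ has no proper non-zero $\OO$-stable abelian subvariety. So every non-zero $\OO$-linear map $\phi:A\to A'$ is an isogeny. Choose one of least degree. It is defined over $L$, so its kernel is $G_L$-stable. Write the $\lambda$-primary part of the kernel as
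\[
C_\lambda\cong\OO/\lambda^{k_1}\oplus\dots\oplus\OO/\lambda^{k_n},\qquad k_1\geq\dots\geq k_n\geq0 .
\]
We have $k_n=0$, for otherwise $\phi$ would be divisible by a generator of $\lambda$. If $k_r-k_{r+1}\geq k(\lambda)$ for some $r<n$, then $(\lambda^{k_{r+1}}C_\lambda)[\lambda^{k(\lambda)}]$ is stable and free of rank $r$, contrary to~\eqref{eq:nosub}. Therefore $k_1\leq(n-1)(k(\lambda)-1)$, and we may take
\[
B_1=\prod_\lambda(\Nm\lambda)^{n^2(k(\lambda)-1)} .\qedhere
\]
\end{proof}

It remains to handle the abelian varieties with extra endomorphisms. We show that each has an extra endomorphism of bounded size.

\begin{proposition}\label{prop:endo}
One can compute a positive integer $B_2$ with the following property. If $A\in\Ab(L,S)$ and $\End_\OO(A)\neq\OO$, then the centre of $\End_\OO(A)$ contains an element $z\notin\OO$ whose eigenvalues on $H_1(A,\C)$ have absolute value at most $B_2$.
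\end{proposition}

\begin{proof}
Let $C$ be the centre of the semisimple $E$-algebra $D=\End_\OO(A)\otimes\Q$. Suppose that $C=E$, so that $D$ is central simple, of dimension $j^2$ say. For either embedding of $E$ in $\C$, the algebra $D\otimes_E\C\cong M_j(\C)$ acts on the corresponding eigenspace of the Lie algebra. Then $j$ divides both $a$ and $b$, so $D=E$, contrary to assumption. Hence $C\neq E$.

Choose $\ell$ and $\lambda$ as in Lemma~\ref{lem:generic}, add the primes above $\ell$ to $S$, and put $V=V_\lambda A$. By Faltings' Isogeny Theorem, $\End_{G^\circ}(V)=D\otimes_E\Q_\ell$. So the primitive idempotents of $C\otimes_E\Qb_\ell$ are the projectors onto the $G^\circ$-isotypic components $V_1,\dots,V_k$ of $V\otimes\Qb_\ell$. These components are $G_L$-stable, as the endomorphisms of $A$ are defined over $L$.

By Theorem~\ref{thm:SP}(b), two irreducible submodules with a common weight have the same highest weight and are isomorphic. So a general element of a maximal torus of $G^\circ$ has no eigenvalue common to two different $V_i$. The $\Q_\ell$-representation $U=\End(V)/\End_C(V)$ becomes $\bigoplus_{i\neq j}\Hom(V_i,V_j)$ over $\Qb_\ell$. By Zariski density,
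\[
\Phi(\sigma)=\det(1-\sigma\mid U)
\]
is therefore a non-zero virtual character, of size at most $2^{n^2}$. Apply Lemma~\ref{lem:test} twice, to obtain computable sets $T_1,T_2$ with no residue characteristic in common. There are $v_1\in T_1$ and $v_2\in T_2$ at which $\Phi$ does not vanish.

Let $v$ be either of these primes, let $A_v$ be the reduction of $A$, and let $F_v$ be its Frobenius endomorphism. No eigenvalue of $F_v$ occurs in two different $V_i$, so the projectors onto the $V_i$ are polynomials in $F_v$. The algebra $\End_\OO(A_v)\otimes_\OO\Qb_\ell$ acts faithfully on $V\otimes\Qb_\ell$. It follows that
\[
C\subset E[F_v]\qquad\text{inside }\End(A_v)\otimes\Q .
\]
Since $F_v$ is semisimple, $\OO[F_v]\cong\OO[t]/(P^\flat)$, where $P^\flat$ is the square-free part of $P_{A,v}$. Let $\Delta_v$ be the norm of the discriminant of $P^\flat$. This non-zero integer multiplies the maximal order of $E[F_v]$ into $\OO[F_v]$. So, for any $z_0\in C$ that is integral over $\Z$, the element $\Delta_vz_0$ preserves $T_qA$ for every prime $q$ other than the residue characteristic of $v$. Consequently $z=\Delta_{v_1}\Delta_{v_2}z_0$ preserves every Tate module of $A$, and thus lies in $\End_\OO(A)$.

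The integers $\Delta_{v_1},\Delta_{v_2}$ belong to a computable finite list. Moreover, $C$ is isomorphic to one of the finitely many $E$-subalgebras of the \'etale algebras $E[t]/(P^\flat)$, with $P\in\cW_v$ and $v\in T_1$. In each of these subalgebras other than $E$, choose in advance an integral element $z_0\notin E$. This leaves a computable finite list of possible eigenvalues for $z$.
\end{proof}

\section{Computing all the Rational Points of a Curve}\label{sec:main}

We say that a family over $X$ is \emph{defined over $(L,S)$} if $L$ contains $K$, all the data of the family are defined over $L$, and they spread out over the ring of $S$-integers as follows: $X$ and $Y$ to smooth projective curves, $f$ to a finite \'etale map, and $\cA$ to an abelian scheme with $\OO$-action. Since $Y$ is projective, we then have $\cA_y\in\Ab(L,S)$ for every $y\in Y(L)$.

\begin{proposition}\label{prop:trap}
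Given a family defined over $(L,S)$, one can compute $d$ such that, for all $y,y'\in Y(L)$ with $\Hom_\OO(\cA_y,\cA_{y'})\neq0$, we have $y\in\Xi_d$ or $(y,y')\in Z_d$.
\end{proposition}

\begin{proof}
Let $\dagger$ be the Rosati involution of $\Theta_y$. As $\Theta_y$ is $\omega$-invariant, we have $\omega^\dagger=\overline\omega$.

Suppose that $\End_\OO(\cA_y)\neq\OO$, and take $z$ as in Proposition~\ref{prop:endo}. The involution $\dagger$ preserves $\End_\OO(\cA_y)\otimes\Q$, and hence its centre. Being positive, it acts on that centre as complex conjugation under every homomorphism to $\C$. So the eigenvalues of $z^\dagger z$ are at most $B_2^2$, which means that $B_2^2\Theta_y-z^*\Theta_y$ is nef.

Suppose instead that $\End_\OO(\cA_y)=\OO$, and take an isogeny $\phi$ as in Proposition~\ref{prop:isogeny}. The class $\phi^*\Theta_{y'}$ is $\omega$-invariant, so it corresponds to a $\dagger$-fixed element of $\End_\OO(\cA_y)\otimes\Q=E$. Hence it is numerically equal to $\kappa\Theta_y$ with $\kappa\in\Q$. Comparing top self-intersections gives $\kappa^n=\deg\phi$, so $\kappa\leq B_1$.

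By~\eqref{eq:complexity}, we may take $d=(1+\max(B_1,B_2^2))^n\mu$.
\end{proof}

Call a pair $(y,y')$ \emph{unrelated} if $\Hom_\OO(\cA_y,\cA_{y'})=0$.

\begin{proposition}\label{prop:unrelated}
Given a family defined over $(L,S)$ and an integer $s\geq1$, one can compute a finite set $T$ of primes outside $S$ with the following property. For any collection of at most $s$ unrelated pairs $(y_i,y_i')$ in $Y(L)^2$, there is $w\in T$ such that $y_i\not\equiv y_i'\bmod w$ for all $i$.
\end{proposition}

\begin{proof}
Choose $\ell$ and $\lambda$ as in Lemma~\ref{lem:generic}, add the primes above $\ell$ to $S$, and let $\rho_y$ be the representation on $V_\lambda\cA_y$. The virtual character
\[
\Phi=\prod_i(\tr\rho_{y_i}-\tr\rho_{y_i'})
\]
has size bounded in terms of $n$ and $s$. Let $T$ be the corresponding set from Lemma~\ref{lem:test}.

Suppose that $\Phi=0$. Consider the Zariski closure of the image of $G_L$ under the direct sum of all the $\rho_{y_i}$ and $\rho_{y_i'}$. Its identity component is irreducible, so one factor of $\Phi$ vanishes on it. Then $\tr\rho_{y_i}=\tr\rho_{y_i'}$ on an open subgroup of $G_L$, for some $i$. By Faltings' Isogeny Theorem the two representations are isomorphic on this subgroup, and $\Hom_\OO(\cA_{y_i},\cA_{y_i'})\neq0$. This is a contradiction.

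Hence $\Phi(\Frob_w)\neq0$ for some $w\in T$. Two points that are congruent modulo $w$ have the same special fibre, with the same $\OO$-action, and so the same trace at $\Frob_w$. Thus $w$ separates every pair.
\end{proof}

\begin{proposition}\label{prop:sep}
Given a curve $X/K$ of genus at least $2$ and an integer $s\geq2$, one can compute a finite set $T_s$ of primes of good reduction such that every subset of $X(K)$ with at most $s$ elements injects into $X(\F_v)$ for some $v\in T_s$.
\end{proposition}

\begin{proof}
Run the following procedure on each family over $X$ in turn, until one is not discarded.
\begin{enumerate}
\item Compute $(L,S)$ over which the family is defined, such that $f^{-1}(P)\subset Y(L)$ for all $P\in X(K)$. To do so, start from any pair $(L_0,S_0)$ over which the family is defined, adjoin all extensions of $L_0$ of degree at most $\deg f$ that are unramified outside $S_0$, and take the Galois closure over $\Q$.

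\item Compute $d$ by Proposition~\ref{prop:trap}, and discard the family if~\eqref{eq:finite} fails for $d$. Otherwise let $\Gamma\subset X\times X$ be the Zariski closure of
\[
\{(P,Q)\in X(\Qb)^2:\ P\neq Q,\ \text{and }P\in f(\Xi_d)\text{ or }(P,Q)\in(f\times f)(Z_d)\}.
\]
The displayed set is constructible of dimension at most one, so taking its closure adds finitely many points. Hence $\Sigma=\{R:(R,R)\in\Gamma\}$ is finite.

\item Enlarge $(L,S)$ to $(L',S')$ so that $\Gamma$ and all points of $f^{-1}(\Sigma)$ are defined over $L'$. Choose $S'$ so that, modulo each $w\notin S'$, the reduction of $\Gamma$ meets the diagonal only in reductions of the points $(R,R)$ with $R\in\Sigma$.

\item Compute $d'$ by Proposition~\ref{prop:trap} for $(L',S')$, and discard the family if~\eqref{eq:finite} fails for $d'$. Otherwise compute the finite set
\[
\Omega=X(K)\cap f\bigl(\Xi_{d'}\cup\{y:(y,y')\in Z_{d'}\text{ for some }y'\in f^{-1}(\Sigma)\}\bigr).
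\]
Enlarge $S'$ so that it contains all primes above the bad primes of $X/K$, and so that the points of $\Omega$ are distinct modulo every $w\notin S'$.

\item Apply Proposition~\ref{prop:unrelated} over $(L',S')$ with the integer $s^2(1+|\Sigma|)\deg f$, obtaining a set $T$. Return the set $T_s$ of primes of $K$ below $T$.
\end{enumerate}
Condition~\eqref{eq:finite} is decidable, since it concerns computable constructible sets. So every step terminates for every family. By Proposition~\ref{prop:family} and Lemma~\ref{lem:loci}, some family is not discarded.

To prove that the output is correct, take a set of at most $s$ points of $X(K)$. Two distinct points of $\Omega$ are separated by every $w\notin S'$. Label each other pair of distinct points of the set as $(P,Q)$ with $P\notin\Omega$, and choose $y\in f^{-1}(P)$. There are two cases.
\begin{itemize}
\item If $(P,Q)\notin\Gamma$, then $y\notin\Xi_d$ and $(y,y')\notin Z_d$ for all $y'\in f^{-1}(Q)$. By the choice of $d$, these pairs $(y,y')$ are unrelated. Record them.
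\item If $(P,Q)\in\Gamma$, record instead the pairs $(y,y')$ with $y'\in f^{-1}(\Sigma)$. They are unrelated by the choice of $d'$, because $P\notin\Omega$.
\end{itemize}
At most $s^2(1+|\Sigma|)\deg f$ pairs are recorded, so a single $w\in T$ separates them all.

Suppose that $P\equiv Q\bmod w$ for one of our pairs. In the first case, put $R=Q$. In the second case, the reduction of $(P,Q)$ lies both on the diagonal and on the reduction of $\Gamma$, so Step~3 gives $R\in\Sigma$ with $P\equiv R\bmod w$. In both cases the reduction of $y$ lies over the reduction of $R$. Since $f$ is finite \'etale at $w$ and $f^{-1}(R)\subset Y(L')$, we get $y\equiv y'\bmod w$ for some $y'\in f^{-1}(R)$. But $(y,y')$ was recorded, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
By Proposition~\ref{prop:sep} with $s=2$, the set $X(K)$ injects into $\prod_{v\in T_2}X(\F_v)$. So it has fewer than $s=2+\prod_{v\in T_2}|X(\F_v)|$ elements, and $T=T_s$ has the required property.

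Put $N=\prod_{v\in T}|J(\F_v)|$. If $P-Q\in NJ(K)$, then $P-Q$ reduces to zero in $J(\F_v)$ for every $v\in T$. Distinct points of a curve of positive genus are not linearly equivalent. Hence $P\equiv Q\bmod v$ for every $v\in T$, and so $P=Q$.
\end{proof}

\begin{remark}
Theorem~\ref{thm:wald} and the monodromy theorem of~\cite{LLS} serve only to show that two searches stop: the search for $k(\lambda)$ and the search for a family. The correctness of the output depends on neither.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:reduce}]
Knowing $X(K)$, we know whether it is empty. Conversely, assume an oracle for the Existence Problem and query it on $X$. If $X(K)$ is empty, stop. Otherwise search for a point $P_0\in X(K)$, embed $X$ in $J$ by $P\mapsto P-P_0$, and compute $N$ by Theorem~\ref{thm:sep}.

We now carry out the usual $N$-descent (see~\cite{Sto07,Sto11}). The Kummer map $J(K)/NJ(K)\to H^1(K,J[N])$ is injective. Its image lies in the finite, computable group of classes unramified at all primes of good reduction not dividing $N$. For each class $\xi$ in this group, compute the corresponding twist $X_\xi\to X$ of the \'etale cover $[N]^{-1}(X)\to X$. Each $X_\xi$ is a curve over $K$ of genus at least $2$, and a point $P\in X(K)$ lifts to $X_\xi(K)$ exactly when the Kummer class of $P-P_0$ is $\xi$.

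So $X(K)$ is the union of the images of the sets $X_\xi(K)$, and by the choice of $N$ each image has at most one element. Query every $X_\xi$. For each positive answer, search for one point of $X_\xi(K)$ and output its image in $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conditional}]
A \emph{witness} for a curve $X'/K$ is a torsor over $X'$, under a finite $K$-group scheme, none of whose twists has points over every completion of $K$. A witness proves that $X'(K)$ is empty. Torsors can be enumerated, and one can decide whether a given torsor is a witness: only a computable finite list of twists can be everywhere locally soluble, and local solubility is decidable. By compactness, a witness exists if and only if no adelic point of $X'$ survives descent along all finite torsors~\cite[\S5]{Sto07}.

Run the reduction of Theorem~\ref{thm:reduce}, answering each query $X'$ by alternating between a search for a point and a search for a witness. Every answer obtained in this way is correct. It remains to show that, under (i) or (ii), a queried curve $X'$ with no witness has a rational point. Such a curve has an adelic point that survives all finite descents.

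Assume (i). By a theorem of Harari and Stix~\cite{HS}, the existence of such an adelic point implies that $\pi_1(X')\to G_K$ has a section. As $X'$ is a finite \'etale cover of $X$, this is also a section for $X$, so it comes from some $P\in X(K)$. Its image lies in $\pi_1(X')$, so $G_K$ fixes a point in the fibre of $X'$ over $P$. Thus $X'(K)\neq\emptyset$.

Assume (ii). Stoll~\cite[\S7]{Sto07} proved that, on a curve, the adelic points surviving all finite abelian descents form exactly the Brauer--Manin set. So the Brauer--Manin set of $X'$ is non-empty, and again $X'(K)\neq\emptyset$.
\end{proof}

\appendix

\section{Determinants of Torsion Subrepresentations}\label{sec:raynaud}

We prove Lemma~\ref{lem:raynaud}. Let $w$ be a prime of $L$ above $\ell$, with residue field of size $q=\ell^f$. Choose fundamental characters $\theta_t$ of tame inertia at $w$, one for each level $t$, compatibly in the sense that
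\begin{equation}\label{eq:levels}
\theta_t=\theta_{kt}^{\,1+\ell^t+\dots+\ell^{(k-1)t}} .
\end{equation}
Since $A$ has good reduction at $w$ and $w$ is unramified over $\ell$, Raynaud's theorem~\cite[Corollaire~3.4.4]{Ray74} applies. It says that each character of inertia in the semisimplification of $A[\ell]\otimes\Fb_\ell$ has the form $\theta_t^{\sum_{i<t}\epsilon_i\ell^i}$, for some $t$ and some digits $\epsilon_i\in\{0,1\}$.

Consider an irreducible subquotient of $A[\ell]\otimes\Fb_\ell$ for the decomposition group at $w$, of dimension $r'$. Wild inertia acts trivially on it, and tame inertia acts through characters $\psi,\psi^q,\dots,\psi^{q^{r'-1}}$ with $\psi^{q^{r'}}=\psi$. Write $\psi$ in Raynaud's form. By~\eqref{eq:levels}, repeating the digits lets us assume that $fr'$ divides $t$. As $\ell$ is odd, the digits are determined by $\psi$ and $t$. So the relation $\psi^{q^{r'}}=\psi$ makes them periodic with period $fr'$, and we may take $t=fr'$. On inertia, the determinant of the subquotient is then
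\[
\psi^{1+q+\dots+q^{r'-1}}=\theta_f^{\sum_{i<fr'}\epsilon_i\ell^i}=\prod_{j=0}^{f-1}\bigl(\theta_f^{\ell^j}\bigr)^{m_j},\qquad\text{where }0\leq m_j=\sum_{i\equiv j\ (\mathrm{mod}\ f)}\epsilon_i\leq r' .
\]
Multiplying over a composition series, we see that $\delta$ has the same form on inertia at $w$, with exponents between $0$ and $r$.

By local class field theory~\cite[\S1.5]{Ser72}, the characters $\theta_f^{\ell^j}\circ\Art$ on the units at $w$ are the inverses of the reduction map followed by the $f$ embeddings $\F_w\to\Fb_\ell$. As $w$ varies, these embeddings give all the ring homomorphisms $\OO_L\to\Fb_\ell$. Since $\ell$ is unramified, each such homomorphism is $x\mapsto\tau(x)\bmod\mathfrak l$ for a unique $\tau\in\Gal(L/\Q)$. Indexing the exponents by $\tau$ proves the lemma.\qed

\begin{thebibliography}{99}

\bibitem{AL} L.~Alp\"oge and B.~Lawrence. Conditional algorithmic Mordell. arXiv:2408.11653, 2024.

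\bibitem{BLN} Y.~Bilu, F.~Luca, J.~Nieuwveld, J.~Ouaknine, D.~Purser, and J.~Worrell. Skolem meets Schanuel. In \emph{MFCS}, 2022.

\bibitem{BH} G.~B\"ockle and C.-Y.~Hui. Weak abelian direct summands and irreducibility of Galois representations. arXiv:2404.08954, 2024.

\bibitem{Fal} G.~Faltings. Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern. \emph{Invent. Math.} 73, 1983.

\bibitem{SGA} A.~Grothendieck. \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}. Lecture Notes in Math. 288, Springer, 1972.

\bibitem{HS} D.~Harari and J.~Stix. Descent obstruction and fundamental exact sequence. In \emph{The Arithmetic of Fundamental Groups: PIA 2010}. Springer, 2012.

\bibitem{Hen} G.~Henniart. Repr\'esentations $\ell$-adiques ab\'eliennes. In \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1980--81}. Birkh\"auser, 1982.

\bibitem{Kim03} M.~Kim. Relating decision and search algorithms for rational points on curves of higher genus. \emph{Arch. Math. Logic} 42, 2003.

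\bibitem{Kim12} M.~Kim. Remark on fundamental groups and effective Diophantine methods for hyperbolic curves. In \emph{Number Theory, Analysis and Geometry: In Memory of Serge Lang}. Springer, 2012. arXiv:0708.1115.

\bibitem{LLS} A.~Landesman, D.~Litt, and W.~Sawin. Big monodromy for higher Prym representations. arXiv:2401.13906, 2024.

\bibitem{LV14} E.~Larson and D.~Vaintrob. Determinants of subquotients of Galois representations associated with abelian varieties. \emph{J. Inst. Math. Jussieu} 13, 2014.

\bibitem{LV20} B.~Lawrence and A.~Venkatesh. Diophantine problems and $p$-adic period mappings. \emph{Invent. Math.} 221, 2020.

\bibitem{MW} D.~Masser and G.~W\"ustholz. Isogeny estimates for abelian varieties, and finiteness theorems. \emph{Ann. of Math.} 137, 1993.

\bibitem{Maz} B.~Mazur. Rational isogenies of prime degree. \emph{Invent. Math.} 44, 1978.

\bibitem{Pink} R.~Pink. $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture. \emph{J. Reine Angew. Math.} 495, 1998.

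\bibitem{Poo06} B.~Poonen. Heuristics for the Brauer--Manin obstruction for curves. \emph{Experiment. Math.} 15, 2006.

\bibitem{Poo09} B.~Poonen. Existence of rational points on smooth projective varieties. \emph{J. Eur. Math. Soc.} 11, 2009.

\bibitem{Ray74} M.~Raynaud. Sch\'emas en groupes de type $(p,\dots,p)$. \emph{Bull. Soc. Math. France} 102, 1974.

\bibitem{Ray85} M.~Raynaud. Hauteurs et isog\'enies. \emph{Ast\'erisque} 127, 1985.

\bibitem{Rib76} K.~Ribet. Galois action on division points of abelian varieties with real multiplications. \emph{Amer. J. Math.} 98, 1976.

\bibitem{Rib83} K.~Ribet. Hodge classes on certain types of abelian varieties. \emph{Amer. J. Math.} 105, 1983.

\bibitem{ST} N.~Salter and B.~Tshishiku. Arithmeticity of the monodromy of some Kodaira fibrations. \emph{Compos. Math.} 156, 2020.

\bibitem{Sen} S.~Sen. Lie algebras of Galois groups arising from Hodge--Tate modules. \emph{Ann. of Math.} 97, 1973.

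\bibitem{Ser67} J.-P.~Serre. Sur les groupes de Galois attach\'es aux groupes $p$-divisibles. In \emph{Proceedings of a Conference on Local Fields}. Springer, 1967.

\bibitem{Ser72} J.-P.~Serre. Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques. \emph{Invent. Math.} 15, 1972.

\bibitem{Sil} A.~Silverberg. Fields of definition for homomorphisms of abelian varieties. \emph{J. Pure Appl. Algebra} 77, 1992.

\bibitem{Sto07} M.~Stoll. Finite descent obstructions and rational points on curves. \emph{Algebra Number Theory} 1, 2007.

\bibitem{Sto11} M.~Stoll. Rational points on curves. \emph{J. Th\'eor. Nombres Bordeaux} 23, 2011.

\bibitem{Szp} L.~Szpiro. Un peu d'effectivit\'e. \emph{Ast\'erisque} 127, 1985.

\bibitem{Wal} M.~Waldschmidt. Transcendance et exponentielles en plusieurs variables. \emph{Invent. Math.} 63, 1981.

\end{thebibliography}
\end{document}
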